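# Instance optimality of adaptive boundary and finite element methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** An adaptive method is instance optimal if every mesh it produces is, up to constants independent of the data, as good as the best mesh of comparable size. We prove that the standard adaptive boundary element method with Dörfler marking is instance optimal with respect to its estimator, on polygons and polyhedra. The same proof shows that the standard adaptive finite element method is instance optimal in every dimension and for every bulk parameter. We then introduce a marking rule with memory. It makes boundary element methods, including isogeometric methods with variable knot multiplicities, instance optimal for the energy error itself. This needs no extra regularity of the data, oscillation term, saturation assumption or coarsening.

## 1. Introduction

Gantner, Praetorius and Schimanko [GPS] analyse an adaptive isogeometric boundary element method (BEM) that steers both mesh size and local smoothness. They prove that its error estimator decays at the best possible algebraic rate. The question behind such results is stronger: is each computed mesh essentially the best one of its size, preferably for the true error?

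**Known results for BEM.** Optimal algebraic rates are known for the weighted-residual estimator [FKMP, G, FFKMP, GPS] and for a locally equivalent functional estimator [BFPP]. For the two-level estimator they are known under a saturation assumption [PRS]. The weighted-residual estimator needs extra regularity of the data and is in general only known to bound the error from above. Optimal rates for the energy error are known for lowest-order elements on polygons with smooth data [AFFKP], and for wavelet methods [DHS]. For Faermann's reliable and efficient estimator [F], only plain convergence is known [FFMPS]. To our knowledge, no adaptive BEM without coarsening has been proved instance optimal.

**Known results for finite elements (FEM).** Dörfler marking is rate optimal for small bulk parameters [S1, CKNS, CFPP]. For the Poisson problem, Diening and Storn [DS] recently removed the smallness condition, and Li [L] proved rate optimality of maximum marking. Instance optimality without coarsening was proved by Diening, Kreuzer and Stevenson [DKS] and extended in [KS, IP]. These results hold only in two dimensions and only for a modified maximum strategy. Other results of this type rely on coarsening [BDD, CNSV, FGN].

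**New results.**

- Theorem A: the unmodified standard algorithms are instance optimal. This covers BEM in two and three dimensions and FEM in every dimension.
- Theorem B: with a new marking rule, BEM is instance optimal for the energy error and all data in the dual of the energy space.
- Theorem C: a variant of this rule gives an $hp$-adaptive BEM that converges exponentially without coarsening.

All results count degrees of freedom rather than arithmetic work. They assume exact Galerkin solutions and indicators.

## 2. Setting and statements

### 2.1 Meshes

Fix an initial mesh. We identify a mesh with the finite set $A$ of refinement operations that produce it, and write $\partial A$ for the operations available next. Thus $B$ refines $A$ if and only if $A\subset B$.

*Simplicial meshes.* An operation is the bisection of a simplex and is identified with that simplex. So $\partial A$ is the set of elements, and $|A|$ is the number of elements added to the initial mesh. The admissible meshes are the conforming newest-vertex bisection meshes, initialized as in [BDD] or [DGS]. On curves they are the bisection meshes in which the parameter lengths of neighbours have ratio at most $2\kappa_0$, where $\kappa_0$ is the largest initial ratio.

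*Knot vectors.* Here the admissible family is that of [GPS, §2.6]: admissible partitions of a closed curve, with interior multiplicities between their initial values and the degree $p$. An operation $(z,m)$ raises the multiplicity of the point $z$ from $m-1$ to $m$. The set $\partial A$ contains the insertion of the midpoint of each element, and the next multiplicity increase at each node of multiplicity less than $p$. Now $|A|$ is the number of added knots.

All meshes below are admissible. We use three standard facts [BDD, S2, DGS, AFFKP].

1. Unions of admissible meshes are admissible.
2. For $M\subset\partial A$ there is a smallest admissible mesh $\operatorname{refine}(A,M)$ containing $A\cup M$.
3. If $A_0=\emptyset$ and $A_{\ell+1}=\operatorname{refine}(A_\ell,M_\ell)$, then
$$|A_L|\le C_{\rm cl}\sum_{\ell<L}|M_\ell|. \tag{1}$$

Multiplicity increases force no further operations, so these facts carry over to knot vectors.

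Intersections of admissible meshes are also admissible. Indeed, let $D$ be the largest admissible subset of $A\cap B$. If $D\ne A\cap B$, some $a\in\partial D$ lies in $A\cap B$. Then $\operatorname{refine}(D,\{a\})\subset A\cap B$, a contradiction.

### 2.2 Problems

We solve $\mathcal Lu=f$, where $\mathcal L:H\to H^*$ is bounded, symmetric and elliptic, with energy norm $\|\cdot\|$. Let $u_A\in X_A$ be the Galerkin solution, and put
$$e_A=\|u-u_A\|,\qquad r_A=f-\mathcal Lu_A .$$
In (V) and (W) below, $\Gamma$ is the connected boundary of a bounded Lipschitz polygon or polyhedron in $\mathbb R^{n+1}$, $n\in\{1,2\}$.

- **(V)** $\mathcal L$ is the Laplace single-layer operator $\mathfrak V$ on $H=H^{-1/2}(\Gamma)$, with $\operatorname{diam}\Gamma<1$ if $n=1$. The space $X_A$ consists of discontinuous piecewise polynomials of degree $p\ge0$.
- **(W)** $\mathcal Lv=\mathfrak Wv+\langle v,1\rangle 1$ is the stabilized hypersingular operator on $H=H^{1/2}(\Gamma)$. The space $X_A$ consists of continuous piecewise polynomials of degree $p\ge1$.
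- **(N)** $\mathcal L$ is as in (W), on a closed piecewise $C^1$ Lipschitz curve. The space $X_A$ is the NURBS space of [GPS, §2.8], with fixed weight function.
- **(P)** $\mathcal L=-\Delta$ on $H=H_0^1(\Omega)$, for a bounded polyhedral Lipschitz domain $\Omega\subset\mathbb R^d$, $d\ge2$. The space $X_A$ is the Lagrange space of degree $p\ge1$.

Constants, including those hidden in $\lesssim$, may depend on the geometry, the initial mesh and weights, $p$, and the marking parameters. **They never depend on $f$ or on the refined meshes.**

Given indicators $\eta_A(a)$ for $a\in\partial A$, and any set $S$ of operations, put
$$\eta_A(S)^2=\sum_{a\in S\cap\partial A}\eta_A(a)^2,\qquad \eta_A=\eta_A(\partial A),\qquad \pi_A(S)=\frac{\eta_A(S)^2}{\eta_A^2}.$$
The adaptive loop starts from $A_0=\emptyset$. It solves, estimates, marks $M_\ell\subset\partial A_\ell$, and refines. It stops if $\eta_\ell=0$. An index $\ell$ always stands for $A_\ell$.

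The loop is *instance optimal* for a quantity $E$ if there is a constant $C$ such that
$$E_\ell\le C\min\{E_B:\ C|B|\le|A_\ell|\}\qquad\text{for all }\ell\text{ and all data}.$$
This implies optimality for every algebraic rate. It also covers non-algebraic and pre-asymptotic behaviour.

### 2.3 The standard algorithms

With $h_T=|T|^{1/\dim T}$, the standard residual indicators $\eta_A(T)^2$ are:

- for (V) with $f\in H^1(\Gamma)$: $\ h_T\|\nabla_\Gamma r_A\|_{L^2(T)}^2$;
- for (W) with $f\in L^2(\Gamma)$ of mean zero: $\ h_T\|r_A\|_{L^2(T)}^2$;
- for (P) with $f\in L^2(\Omega)$: $\ h_T^2\|f+\Delta u_A\|_{L^2(T)}^2+h_T\|[\partial_\nu u_A]\|_{L^2(\partial T\cap\Omega)}^2$.

*Dörfler marking* chooses $M_\ell$ with $\pi_\ell(M_\ell)\ge\theta$ and with minimal cardinality up to a fixed factor. *Maximum marking* chooses a nonempty set of elements with $\eta_\ell(T)\ge\mu\max_{T'}\eta_\ell(T')$, for instance all such elements.

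**Theorem A.** *With the standard residual indicators, the adaptive loop is instance optimal for $\eta$ in each of these cases:*

1. *(V) or (W), with Dörfler marking and $0<\theta<\theta_{\rm opt}$, where $\theta_{\rm opt}$ is the threshold of the known rate theory, recalled in (K3) below.*
2. *(P), with Dörfler marking and any $\theta\in(0,1)$.*
3. *(P) with $p=1$, with maximum marking and any $\mu\in(0,1]$. Here, as in [L], marked simplices undergo a fixed number of bisection generations that creates a node inside each of their facets.*

For (P), $\eta_A$ is equivalent to the energy error plus data oscillation. Parts 2 and 3 therefore give instance optimality in exactly the sense of [DKS].

### 2.4 Energy indicators and marking with memory

In (V) and (W), let $(\varphi_i)$ be the hat functions of the current mesh. In (N), let it be the NURBS basis of $X_A$, in which the first and last NURBS are added together. Put $\omega_i=\operatorname{supp}\varphi_i$ and
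$$|v|_\omega^2=\int_\omega\int_\omega\frac{|v(x)-v(y)|^2}{|x-y|^{n+1}}\,dx\,dy,\qquad \|v\|_{1/2}^2=\|v\|_{L^2(\Gamma)}^2+|v|_\Gamma^2 .$$
Let $\|\cdot\|_{-1/2}$ be the dual norm. Define
$$\rho_i=|r_A|_{\omega_i}\ \text{ in (V)},\qquad \rho_i=\|\varphi_ir_A\|_{-1/2}\ \text{ in (W) and (N)}.$$
The first is Faermann's indicator [F]. The second is a localized residual norm in the spirit of [NPZ]. Its square is equivalent to the single-layer energy $\langle\mathfrak V(\varphi_ir_A),\varphi_ir_A\rangle$, which may be used instead.

In (V) and (W), the *energy indicator* $\eta_A(T)^2$ is the sum of $\rho_i^2$ over the vertices of $T$.

In (N), let $D(a)$ be the closed element that $a$ bisects, or the node whose multiplicity it raises. Let $U^k(\omega)$ denote $\omega$ enlarged by $k$ layers of elements. Then $\eta_A(a)^2$ is the sum of $\rho_i^2$ over all $i$ for which $\omega_i$ meets $U^{2p+1}(D(a))$.

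**Marking with memory**, with parameter $\theta\in[0,1)$. Every operation has a credit $c(a)$, initially $0$. In step $\ell$, put
$$S_\ell(t)=\{a\in\partial A_\ell:\ c(a)+t\,\pi_\ell(a)\ge1\}.$$
Let $t_\ell$ be the smallest $t\ge0$ with $\pi_\ell(S_\ell(t))>\theta$. Mark $M_\ell=S_\ell(t_\ell)$. For all $a\in\partial A_\ell$, replace $c(a)$ by $\min\{1,c(a)+t_\ell\pi_\ell(a)\}$.

The number $t_\ell$ exists because $t\mapsto\pi_\ell(S_\ell(t))$ is a right-continuous nondecreasing step function that reaches $1$. In effect, the rule is Dörfler marking with the operations sorted by $\eta_\ell(a)^2/(1-c(a))$.

**Theorem B.** *Consider (V), (W) or (N) with the energy indicators. There are constants $\theta_*>0$ and $C$ such that, for every $f\in H^*$ and $0\le\theta<\theta_*$, marking with memory gives*
$$\Big(1-\frac{\theta}{\theta_*}-C\,\frac{|B|}{|A_\ell|}\Big)\,e_\ell^2\le e_B^2\qquad\text{for all }\ell\ge1\text{ and all meshes }B .$$
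*In particular, the loop is instance optimal for the energy error. For $\theta=0$, the error constant tends to $1$ as $|B|/|A_\ell|\to0$.*

In (N), the competitor $B$ may use any admissible knot multiplicities.

## 3. A counting theorem for the standard loop

The proof of rate optimality [S1] compares $M_\ell$ with a whole competitor mesh $B$, and so pays for $B$ in every step. We compare $M_\ell$ only with the part of $B$ that the algorithm itself is about to create. Each operation of $B$ is then charged a bounded amount in total. A related count is used for orthogonal matching pursuit in [CDD].

**Theorem 1.** *Let the nested meshes $A_\ell$ satisfy (1). Suppose there are $C_1,\dots,C_4\ge1$ and $\kappa\in(0,1)$ such that:*

- **(H1)** $\eta_B\le C_1\eta_A$ *whenever* $A\subset B$;
- **(H2)** $\eta_{A\cap B}\le C_2(\eta_A+\eta_B)$ *for all* $A,B$;
- **(H3)** $\sum_{j\ge\ell}\eta_j(M_j)^2\le C_3\eta_\ell^2$ *for all* $\ell$;
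- **(H4)** $|M_\ell|\le C_4\,\pi_\ell(M_\ell)\,|B\setminus A_\ell|$ *whenever* $\eta_\ell>0$, $B\supset A_\ell$ *and* $\eta_B\le\kappa\eta_\ell$.

*Put $\varepsilon=\kappa/(2C_1C_2)$. Then, for all $L$ and $B$,*
$$\eta_L>C_1\varepsilon^{-1}\eta_B\quad\Longrightarrow\quad |A_{L+1}|\le C_{\rm cl}C_3C_4\,\varepsilon^{-2}\,|B| .$$

Since $|A_L|<|A_{L+1}|$ whenever something is marked, this gives instance optimality for $\eta$.

*Proof.* By (H1), $\eta_B<\varepsilon\eta_\ell$ for all $\ell\le L$. For each such $\ell$, let $k(\ell)$ be the first index $k>\ell$ with $\eta_k\le\varepsilon\eta_\ell$, and set
$$B_\ell=A_\ell\cup\big(A_{k(\ell)}\cap B\big).$$
If there is no such index, set $k(\ell)=\infty$ and $B_\ell=A_\ell\cup B$. In both cases, (H1) and (H2) give
$$\eta_{B_\ell}\le 2C_1C_2\,\varepsilon\,\eta_\ell=\kappa\eta_\ell .$$
For $b\in B$, let $I_b=\{\ell\le L:\ b\in B_\ell\setminus A_\ell\}$. Since $B_\ell\setminus A_\ell\subset B$, hypothesis (H4) yields
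$$\sum_{\ell\le L}|M_\ell|\le C_4\sum_{\ell\le L}\pi_\ell(M_\ell)\,|B_\ell\setminus A_\ell|=C_4\sum_{b\in B}\ \sum_{j\in I_b}\pi_j(M_j). \tag{2}$$

Fix $b$ with $I_b\neq\emptyset$, and let $i=\min I_b$. Every $j\in I_b$ satisfies $j<k(i)$. This is trivial if $k(i)=\infty$. Otherwise it follows from $b\in A_{k(i)}$ and $b\notin A_j$. Hence $\eta_j>\varepsilon\eta_i$ for all $j\in I_b$, and (H3) gives
$$\sum_{j\in I_b}\pi_j(M_j)\le\frac1{\varepsilon^2\eta_i^2}\sum_{j\ge i}\eta_j(M_j)^2\le\frac{C_3}{\varepsilon^2}.$$
Insert this into (2) and apply (1). ∎

The only hypothesis that does not come from the existing theory is (H2). We prove it next.

## 4. The common coarsening of two good meshes is good

### 4.1 Localization in $H^{1/2}$

We have $|\Gamma\cap\{|y-x|\le t\}|\lesssim t^n$, and the intrinsic and Euclidean distances on $\Gamma$ are equivalent.

The $\varphi_i$ are nonnegative and sum to one. Each $\omega_i$ is a connected union of boundedly many elements of comparable size, and the $\omega_i$ have bounded overlap. Moreover $\operatorname{Lip}\varphi_i\lesssim1/\operatorname{diam}\omega_i$. For NURBS this follows from the B-spline derivative formula, the bounded mesh ratio and the uniform bounds on the weights [GPS, §§2.6–2.8].

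**Lemma 2.**

*(a) If sets $\sigma_i\subset\Gamma$ have bounded overlap, then $\sum_i|v|_{\sigma_i}^2\lesssim|v|_\Gamma^2$. If in addition $v_i$ vanishes outside $\sigma_i$, then $\|\sum_iv_i\|_{1/2}^2\lesssim\sum_i\|v_i\|_{1/2}^2$.*

*(b) Let $\omega\subset\Gamma$ have diameter $h$. Let $\chi$ vanish outside $\omega$, with $|\chi|\le1$ and $\operatorname{Lip}\chi\lesssim1/h$. If $v$ has mean zero on a set $D\subset\omega$ with $|D|\gtrsim h^n$, then*
$$h^{-1}\|v\|_{L^2(\omega)}^2+\|\chi v\|_{1/2}^2\lesssim|v|_\omega^2 .$$

*Proof.* (a) The first claim is immediate. For almost every $(x,y)$, only boundedly many of the numbers $v_i(x)$ and $v_i(y)$ are nonzero. The second claim follows from Cauchy–Schwarz in the integrands.

(b) For $x\in\omega$,
$$|v(x)|^2\le\frac1{|D|}\int_D|v(x)-v(y)|^2\,dy\lesssim h\int_\omega\frac{|v(x)-v(y)|^2}{|x-y|^{n+1}}\,dy .$$
This bounds the $L^2$ terms. For $|\chi v|_\Gamma$ it suffices by symmetry to integrate over $x\in\omega$ and $y\in\Gamma$. There
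$$|(\chi v)(x)-(\chi v)(y)|\le|\chi(y)|\,|v(x)-v(y)|+|v(x)|\,|\chi(x)-\chi(y)| .$$
The first term contributes at most a multiple of $|v|_\omega^2$. The second contributes at most a multiple of $h^{-1}\|v\|_{L^2(\omega)}^2$, because
$$\int_\Gamma\min\{1,|x-y|/h\}^2\,|x-y|^{-n-1}\,dy\lesssim h^{-1}. \qquad\blacksquare$$

Let $A\subset B$ be simplicial meshes on $\Gamma$. Let $R$ be the union of the refined elements $\partial A\cap B$. Let $I_R$ index the vertices of these elements, and put $\zeta=\sum_{i\in I_R}\varphi_i$. Then $\zeta=1$ on $R$. If $v$ has mean zero on each refined element, Lemma 2 gives
$$\|\zeta v\|_{1/2}^2+\|h_A^{-1/2}v\|_{L^2(\operatorname{supp}\zeta)}^2\lesssim\sum_{i\in I_R}|v|_{\omega_i}^2\lesssim|v|_\Gamma^2, \tag{3}$$
where $h_A$ is the mesh-size function.

### 4.2 Coarsening a discrete function

**Lemma 3.** *Consider (V), (W) or (P), and let $A\subset B$. For every $w\in X_B$ there is $w'\in X_A$ such that $\|w'\|\lesssim\|w\|$ and $w'=w$ on all elements of $\partial A\cap\partial B$.*

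*Proof.* For (W) and (P) we use a Scott–Zhang operator, as in [S1, CKNS]. For each Lagrange node $x$ of $A$, choose an element $T_x\ni x$, unrefined whenever possible. Let $(Jv)(x)$ be the value at $x$ of the $L^2(T_x)$-projection of $v$ onto polynomials of degree $p$. In (P), set the boundary values to zero.

The operator $J$ is uniformly bounded on $H^1_0(\Omega)$ in (P). In (W) it is uniformly bounded on $L^2(\Gamma)$ and $H^1(\Gamma)$, hence on $H^{1/2}(\Gamma)$ by interpolation. By the choice of the $T_x$, the function $w'=Jw$ equals $w$ on unrefined elements.

For (V) we combine duality with a cut-off argument of [FKMP]. Let $Y$ be the space of $A$-piecewise constants supported in $R$. Let $w'$ be the element of smallest $H^{-1/2}$-norm in $\mathbf 1_{\Gamma\setminus R}\,w+Y\subset X_A$. Then $w'=w$ outside $R$, and by duality
$$\|w'\|_{-1/2}=\sup_v\int_{\Gamma\setminus R}wv .$$
The supremum runs over all $v$ with $\|v\|_{1/2}\le1$ and mean zero on each refined element. For such $v$,
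$$\int_{\Gamma\setminus R}wv=\langle w,(1-\zeta)v\rangle+\int_{\Gamma\setminus R}w\,\zeta v .$$
By (3), the first term is $\lesssim\|w\|_{-1/2}$. Since $h_A=h_B$ outside $R$, estimate (3) also bounds the second term by a multiple of $\|h_B^{1/2}w\|_{L^2(\Gamma)}$. The inverse inequality $\|h_B^{1/2}w\|_{L^2(\Gamma)}\lesssim\|w\|_{-1/2}$ for $w\in X_B$ [GHS, Theorem 3.6] finishes the proof. ∎

**Proposition 4.** *For (V), (W) and (P), all meshes $A,B$ satisfy $e_{A\cap B}\lesssim e_A+e_B$.*

For (P), this also follows from Veeser's localization of best errors [V], and it is related to the lower diamond estimate of [DKS]. The following proof covers the nonlocal norms as well.

*Proof.* Apply Lemma 3 to the pair $B\subset A\cup B$ and to $w=u_A-u_B$. Put $v=u_B+w'\in X_B$.

Every element $T$ of $A\cap B$ is an element of $A$ or of $B$. If $T\in\partial B$, then $v$ is a polynomial on $T$. If $T\in\partial A$, then the meshes $B$ and $A\cup B$ coincide on $T$. In that case $v=u_B+w=u_A$ on $T$, which is again a polynomial.

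Hence $v\in X_{A\cap B}$, and
$$e_{A\cap B}\le\|u-v\|\le e_B+\|w'\|\lesssim e_B+\|u_A-u_B\|\lesssim e_A+e_B .\qquad\blacksquare$$

## 5. Proof of Theorem A

We use the following known properties of the standard residual estimators. For (K1)–(K4), see [CFPP, §§3–5], which builds on [CKNS] for (P) and on [FKMP, G, FFKMP] for (V) and (W).

- **(K1)** $e_A\lesssim\eta_A$, and $\eta_B\lesssim\eta_A$ for $A\subset B$.
- **(K2)** For $A\subset B$ and $S=\partial A\cap\partial B$, we have $|\eta_A(S)-\eta_B(S)|\lesssim\|u_A-u_B\|$.
- **(K3)** There is $\theta_{\rm opt}\in(0,1]$ with the following property. For each $0<\theta<\theta_{\rm opt}$ there is $\kappa\in(0,1)$ such that, if $A\subset B$ and $\eta_B\le\kappa\eta_A$, then some $S\subset\partial A$ satisfies $\eta_A(S)^2\ge\theta\eta_A^2$ and $|S|\lesssim|B\setminus A|$. For (P) one may take $\theta_{\rm opt}=1$ [DS, §§2.3 and 3].
- **(K4)** Dörfler marking gives $\eta_{\ell+k}\lesssim q^k\eta_\ell$ with a constant $q<1$.
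- **(K5)** In case 3 of Theorem A, estimate (1) holds with a larger constant. Moreover $\eta_\ell(M_\ell)^2\lesssim G_\ell-G_{\ell+1}$, where $G_\ell=e_\ell^2+\|h_\ell f\|_{L^2(\Omega)}^2$ [L, §4].

We verify the hypotheses of Theorem 1.

*(H1)* is part of (K1).

*(H2).* Let $D=A\cap B$. Since $\partial D\subset\partial A\cup\partial B$, property (K2) gives
$$\eta_D\le\eta_D(\partial A)+\eta_D(\partial B)\lesssim\eta_A+\eta_B+\|u_A-u_D\|+\|u_B-u_D\| .$$
By Galerkin orthogonality, each of the last two terms is at most $e_D$. Proposition 4 and (K1) give $e_D\lesssim\eta_A+\eta_B$.

*(H3) and (H4) for Dörfler marking.* Summing the squares in (K4) gives (H3). If $B\supset A_\ell$ and $\eta_B\le\kappa\eta_\ell$, then (K3) and near-minimality give $|M_\ell|\lesssim|B\setminus A_\ell|$. Since $\pi_\ell(M_\ell)\ge\theta$, this is (H4).

*(H3) and (H4) for maximum marking.* Summing (K5) gives (H3), because $G_\ell\lesssim\eta_\ell^2$ for $p=1$. Let $m_\ell=\max_T\eta_\ell(T)$, and apply (K3) with any fixed $\theta$. For $B\supset A_\ell$ with $\eta_B\le\kappa\eta_\ell$, it gives $\eta_\ell^2\lesssim m_\ell^2\,|B\setminus A_\ell|$. Hence
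$$|M_\ell|\le\frac{\eta_\ell(M_\ell)^2}{\mu^2m_\ell^2}\lesssim\pi_\ell(M_\ell)\,|B\setminus A_\ell| .$$

Theorem 1 now proves all three parts. ∎

## 6. Proof of Theorem B

For general $f\in H^*$, the error can stay constant for arbitrarily many steps, so (H3) is not available. Memory replaces it.

The next argument adapts the primal–dual method for covering problems [BE, CS]. If each indicator stays fixed from the moment its element is created, the rule with $\theta=0$ is closely related to the modified error functionals of tree approximation [BD, B]. Here the indicators may change arbitrarily from step to step.

**Lemma 5.** *Use marking with memory and arbitrary indicators. Let $B$ be a finite set of operations such that $\pi_\ell(B)\ge\beta>\theta$ for all $\ell\le L$. Then*
$$\sum_{\ell\le L}|M_\ell|\le\frac{|B|}{\beta-\theta}.$$

*Proof.* Step $\ell$ increases the total credit by at most $t_\ell$. A marked operation has credit $1$ and is never marked again. Hence $\sum_{\ell\le L}|M_\ell|\le\sum_{\ell\le L}t_\ell$.

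For $t<t_\ell$ we have $\pi_\ell(S_\ell(t))\le\theta$. So step $\ell$ increases the total credit of $B$ by
$$\int_0^{t_\ell}\pi_\ell\big(B\setminus S_\ell(t)\big)\,dt\ge(\beta-\theta)\,t_\ell .$$
The total credit of $B$ never exceeds $|B|$. Therefore $(\beta-\theta)\sum_{\ell\le L}t_\ell\le|B|$. ∎

**Proposition 6.** *For (V), (W) and (N), the energy indicators satisfy*
$$\eta_A^2\le C_{\rm eff}\,e_A^2,\qquad\text{and}\qquad \|u_B-u_A\|^2\le C_{\rm dr}\,\eta_A(B)^2\quad\text{for }A\subset B,$$
*with constants $C_{\rm eff},C_{\rm dr}\ge1$.*

*Proof.* Write $r=r_A$ and $w=u_B-u_A$. Then $\|r\|_{H^*}\lesssim e_A$, and
$$\|w\|^2=\langle r,w-w'\rangle\qquad\text{for all }w'\in X_A. \tag{4}$$

*Case (V).* Lemma 2(a) gives $\eta_A\lesssim|r|_\Gamma\lesssim e_A$. Take $w'$ from Lemma 3, so that $w-w'$ is supported in $R$. The residual has mean zero on every element. Hence (4) and (3) give
$$\|w\|^2=\langle\zeta r,w-w'\rangle\lesssim\|\zeta r\|_{1/2}\,\|w\|\lesssim\eta_A(B)\,\|w\| .$$

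*Cases (W) and (N), first estimate.* Here $\varphi_i\in X_A$, so $\langle r,\varphi_i\rangle=0$. Choose $v_i$ with $\|v_i\|_{1/2}=\rho_i$ and $\langle\varphi_ir,v_i\rangle=\rho_i^2$. Let $\bar v_i$ be the mean of $v_i$ over $\omega_i$. By Lemma 2,
$$\sum_i\rho_i^2=\Big\langle r,\sum_i\varphi_i(v_i-\bar v_i)\Big\rangle\lesssim e_A\Big(\sum_i\rho_i^2\Big)^{1/2}.$$
Each $\rho_i$ enters boundedly many indicators, so $\eta_A\lesssim e_A$.

*Cases (W) and (N), second estimate.* Let $\chi_i$ be the sum of all $\varphi_j$ whose support meets $\omega_i$, and let $\omega_i^+=\operatorname{supp}\chi_i$. Then $\chi_i=1$ on $\omega_i$. If $v\in H^{1/2}(\Gamma)$ has mean $\bar v$ over $\omega_i^+$, Lemma 2(b) gives
$$|\langle r,\varphi_iv\rangle|=|\langle\varphi_ir,\chi_i(v-\bar v)\rangle|\lesssim\rho_i\,|v|_{\omega_i^+}.$$
The left side vanishes if $\varphi_iv\in X_A$. Summing over $i$ and using Lemma 2(a), we get
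$$|\langle r,v\rangle|\lesssim\Big(\sum_{i:\ \varphi_iv\notin X_A}\rho_i^2\Big)^{1/2}\|v\| . \tag{5}$$

In (W), take $v=w-w'$ with $w'$ from Lemma 3. Then $\varphi_iv=0$ unless $i\in I_R$, so (4) and (5) give the claim.

In (N), use the projection $J_A$ onto $X_A$ from [GPS, §4.3]. It is uniformly bounded on $L^2(\Gamma)$ and $H^1(\Gamma)$, hence on $H^{1/2}(\Gamma)$. It reproduces a function on an element $Q$ whenever that function agrees on $U^p(Q)$ with a member of $X_A$.

Suppose $B$ adds no knot in $U^{2p}(Q)$. Then every B-spline of $B$ that is nonzero on $U^p(Q)$ is a B-spline of $A$. Therefore $v=w-J_Aw$ vanishes on $Q$.

Every added knot lies in $D(a)$ for some $a\in\partial A\cap B$. Indeed, it lies either at an old node whose multiplicity $B$ raises, or inside an old element that $B$ bisects. Thus $v$ is supported in the union of the sets $U^{2p+1}(D(a))$ with $a\in\partial A\cap B$. Now (4) and (5) give $\|w\|^2\lesssim\eta_A(B)\|w\|$. ∎

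*Proof of Theorem B.* Put $\theta_*=1/(C_{\rm eff}C_{\rm dr})$, and fix $L\ge1$ and $B$. By Pythagoras and Proposition 6,
$$e_\ell^2-e_B^2\le e_\ell^2-e_{A_\ell\cup B}^2\le C_{\rm dr}\,\eta_\ell(B)^2 .$$
If $e_L\le e_B$, there is nothing to prove. Otherwise $\eta_\ell>0$ for all $\ell\le L$, and since $e_\ell\ge e_L$,
$$\pi_\ell(B)\ge\theta_*\Big(1-\frac{e_B^2}{e_\ell^2}\Big)\ge\theta_*\Big(1-\frac{e_B^2}{e_L^2}\Big)=:\beta .$$
Lemma 5 and (1) give $(\beta-\theta)|A_L|\le C_{\rm cl}|B|$; this is trivial if $\beta\le\theta$. Rearranging proves the theorem with $C=C_{\rm cl}/\theta_*$. ∎

## 7. Exponential convergence without coarsening

Consider (W) with the energy indicators, and use degree $\ell+1$ in step $\ell$. In each step, add $\pi_\ell(T)$ to the credit of every element. Mark the elements whose credit is then at least $1$; there may be none. Write $X_\ell$ for the resulting nested spaces. Let $u_{B,q}$ be the Galerkin solution of degree $q\ge1$ on a mesh $B$, and let $e_{B,q}$ be its error.

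**Theorem C.** *There is a constant $C$, depending only on $\Gamma$ and the initial mesh, such that $\dim X_L\le C(L+1)^{n+1}$ and*
$$e_L\le\max\big\{2e_{B,q},\ 2^{\,q+C|B|-L}\,e_0\big\}\qquad\text{for all }f,\ L,\ B,\ q .$$

*Proof.* Each step adds total credit $1$. Hence $|A_L|\le C_{\rm cl}L$, which bounds the dimension.

The proofs of (5) and of $\eta_A\lesssim e_A$ use only the hat functions and Galerkin orthogonality. Their constants are therefore independent of the degree. In particular, $\eta_\ell=0$ implies $e_\ell=0$.

Assume $e_L>2e_{B,q}$, and let $q\le\ell\le L$. The function $v=u_{B,q}-u_{\ell-1}$ is a polynomial of degree at most $\ell$ on every element of $\partial A_\ell\setminus B$. So $\varphi_iv\in X_\ell$ unless $\varphi_i$ belongs to a vertex of an element of $\partial A_\ell\cap B$. By (5),
$$e_\ell^2=\langle r_\ell,u-u_{B,q}\rangle+\langle r_\ell,v\rangle\le\tfrac12e_\ell^2+C'\eta_\ell(B)\,(e_{B,q}+e_{\ell-1}).$$
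If $e_{\ell-1}\le2e_\ell$, this gives $\eta_\ell(B)\gtrsim e_\ell\gtrsim\eta_\ell$. Thus $\pi_\ell(B)\ge\beta$ for a fixed $\beta>0$. Credits never exceed $2$, so there are at most $2|B|/\beta$ such steps. In every other step between $q$ and $L$, the error is at least halved. ∎

Suppose now that for each $m$ there are $B,q$ with $|B|+q\le m$ and $e_{B,q}=O(e^{-bm})$, for some $b>0$. This is the classical situation on polygons with piecewise analytic data, where $B$ is graded geometrically towards the corners [BGS]. For $n=1$, Theorem C then gives
$$e_L=O\big(\exp(-b'\sqrt{\dim X_L}\,)\big)\quad\text{for some }b'>0 .$$
This is the form of the a priori $hp$ rate. The algorithm reaches it without being told where the singularities are.

## 8. Why Theorem B changes the marking

**The estimates of Proposition 6 do not suffice for ordinary Dörfler marking.** Approximate $u\in L^2(0,1)$ by piecewise constants on dyadic partitions, with $\eta_A(T)=\|u-u_A\|_{L^2(T)}$. Both estimates hold with constant $1$. Fix $\theta\in(0,1)$, and mark the largest indicators until $\pi_\ell(M_\ell)\ge\theta$.

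Given $K\in\mathbb N$ and $0<\delta<\theta$, choose $J=2^m>K+1$ so large that
$$\frac{1-\theta}{J-K-1}<\min\{\delta/K,\ \theta-\delta\}.$$
Let $u$ be a sum of $J$ multiples of Haar functions, one in each dyadic cell of level $m$:

- $K+1$ *deep* ones, supported on intervals of level $m+2J$, with squared norms $\theta-\delta,\delta/K,\dots,\delta/K$;
- $J-K-1$ *shallow* ones, supported on whole cells, with equal squared norms adding up to $1-\theta$.

During the first $2J$ steps, the elements containing deep functions carry total squared indicator at least $\theta$. Each of them has a larger indicator than a shallow cell. So no shallow cell is bisected, and the error stays equal to $1$.

Fewer than $J$ of these steps bisect an interval of level below $m$. Every other step must mark all $K+1$ elements that contain deep functions. Hence $|A_{2J}|\ge(K+1)J$ and $e_{2J}=1$.

On the other hand, $4J$ bisections resolve all shallow functions and the first deep one. This leaves squared error $\delta$. Since $K$ and $\delta$ are arbitrary, instance optimality fails for every $\theta$.

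**Instance optimality detects local smoothness.** In [GPS], the attainable algebraic rates do not depend on the knot multiplicities, and the algorithm admits runs that only bisect [GPS, Remark 3.2(c)]. Let $p\ge2$, and let $u\in X_B$ have a kink at a simple initial knot. Then $e_B=0$, but a run that only bisects never reaches $u$. Such runs are rate optimal but not instance optimal. By Theorem B, marking with memory reaches $u$ exactly with $O(|B|)$ added knots; the proof also bounds the last refinement, because Lemma 5 includes $M_L$.
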